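\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\pr}{\par\vspace{2mm}\noindent{\bf [Proof]}\quad}
\newcommand{\prend}{\hfill{\bf Q.E.D.}\par\vspace{3mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\en}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CA}{{\cal A}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CF}{{\cal F}}
\newcommand{\CM}{{\cal M}}
\newcommand{\CQ}{{\cal Q}}
\newcommand{\CT}{{\cal T}}
\newcommand{\CX}{{\cal X}}
\newcommand{\CY}{{\cal Y}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\G}{{\mathfrak G}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Loc}{{\rm Loc}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\tr}{{\rm tr}}
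\newcommand{\ch}{{\rm ch}}
\newcommand{\wt}{{\rm wt}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prn}{Proposition}[section]
\newtheorem{dfn}{Definition}
\newtheorem{lmm}{Lemma}[section]

\begin{document}
\title{Symmetric orbifolds of complex rank and the uniqueness
conjecture for the moonshine module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every complex number $t\neq 0,1,2,\dots$ we construct a simple vertex
operator algebra of central charge $24t$, with no vectors of weight one,
all of whose modules are direct sums of copies of itself. It follows that the
uniqueness conjecture of Frenkel, Lepowsky and Meurman is false in its
original form: uncountably many vertex operator algebras satisfy their three
conditions. The examples do not satisfy Zhu's Condition $C_2$, and their
characters diverge on part of the upper half-plane.
\end{abstract}

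\section{Introduction}
We work over $\C$ and put $\N=\{0,1,2,\dots\}$. For a vertex operator algebra
(VOA) $V=\oplus V_n$ of central charge $c$ we write
$Y(a,z)=\sum a_{(n)}z^{-n-1}$ and $L(n)=\omega_{(n+1)}$.
A {\it module} is a weak module that is a direct sum of finite-dimensional
generalized eigenspaces of $L(0)$, with eigenvalues bounded below in each coset
of $\Z$. So the irreducible modules are the irreducible ordinary modules.
Following \cite{M1}, {\it rational} will mean that all modules are completely
reducible. {\it Condition $C_2$} says that the vectors $a_{(-2)}b$ span a
subspace of finite codimension. The character of $V$ is
$\ch_qV=\tr_Vq^{L(0)-c/24}$, where $q=e^{2\pi\imath\tau}$.

Zhu \cite{Z} derived the modular invariance of characters from complete
reducibility together with Condition $C_2$. Miyamoto \cite{M1} extended it to
the theta functions of a VOA under these two hypotheses. It is natural to
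ask how much follows from the representation theory alone. The basic test case
is the conjecture of Frenkel, Lepowsky and Meurman (see the introductions of
\cite{FLM} and \cite{DGL}) that the moonshine module $V^\natural$ is the only
VOA $V$ such that
\begin{itemize}
\item[(a)] $V$ is the only irreducible $V$-module,
\item[(b)] the central charge is $24$,
\item[(c)] $V_1=0$.
\end{itemize}
The conjecture is known when $V$ satisfies Condition $C_2$ and $V_2$ is the
Griess algebra \cite{DGL}, and when $V$ is framed \cite{LY}. Some affine VOAs
of negative level satisfy (a) without Condition $C_2$ \cite{AM}, \cite{AK}.
They are generated by $V_1$, and they have rational central charges and
convergent characters.

To explain our construction, put $d_n=\dim V^\natural_{n+1}$. The $n$-th
symmetric orbifold of $V^\natural$ is a VOA of central charge $24n$ with
properties (a) and (c). Its character was found in \cite{DMVV}. As $n$ grows,
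the dimensions of its weight spaces stabilize (cf.\ \cite{Ke}, \cite{GK}) to
the coefficients of
\begin{equation}\label{char}
\prod_{k,l\geq 1}(1-q^{k+l})^{-d_{kl}}=\frac{\Delta}{q\,E_4^2E_6}
=1+196884q^2+42987520q^3+\cdots .
\end{equation}
The structure constants are polynomials in $n$, so we may replace $n$ by a
complex number $t$. This interpolation follows Ivanov and Kerov \cite{IK} and
Deligne \cite{De}; for vertex algebras in Deligne categories see \cite{Ze}.
The difficulty is to classify the modules of the resulting VOA $V^{(t)}$,
which is not strongly finitely generated. We first show that every module
carries operators counting the cycles of a permutation, with complex
eigenvalues (Theorem A). This is an analogue of the theorem of Kac and Radul
\cite{KR} on quasifinite modules. We then show that the twist fields join and
split these cycles, and that they can lower the weight of everything except the
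vacuum.

The character in the theorem below diverges at $\tau=\imath$. So Condition $C_2$
fails, and without it a rational VOA with a single irreducible module need not
have a convergent character or a rational central charge. Two related
problems are not settled here. One is the uniqueness of $V^\natural$ when
Condition $C_2$ or unitarity is added to (a)--(c). The other is Zhu's conjecture
that complete reducibility of all $\N$-graded weak modules implies Condition
$C_2$; see the example at the end of the paper.

\vspace{4mm}
\noindent{\bf Main Theorem}\quad{\it
For each $t\in\C\setminus\N$ there is a simple VOA $V^{(t)}$ of central charge
$24t$ with the following properties.
\begin{itemize}
\item[{\rm (1)}] $V^{(t)}_0=\C\1$, $V^{(t)}_1=0$ and
$\ch_qV^{(t)}=q^{-t-1}\Delta/(E_4^2E_6)$.
\item[{\rm (2)}] Every $V^{(t)}$-module is a direct sum of copies of $V^{(t)}$.
\item[{\rm (3)}] For $t\notin\Z$, the VOA $V^{(t)}\otimes V^{(1-t)}$ is rational
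and satisfies {\rm (a), (b), (c)}. It is not isomorphic to $V^\natural$, and its
isomorphism class determines the set $\{t,1-t\}$.
\end{itemize}}

\section{VOA}
From now on $U=V^\natural$. Every weak module of $U$, or of $U\otimes U$, is a
direct sum of copies of that VOA \cite{DLM}. We have $U_0=\C\1$, $U_1=0$ and
$\dim U_n\geq2$ for $n\geq2$. The conformal vector is a sum of $48$ commuting
conformal vectors $e_1,\dots,e_{48}$, each generating $L(\frac12,0)$ \cite{DMZ}.
For each of them the module $L(\frac12,\frac1{16})$ occurs in $U$ \cite{M2}.
Since $\omega_{(1)}=L(0)$ and $\omega_{(3)}\omega=12\cdot\1$, the vectors
$a_{(j)}b$ with $j\geq0$ span $U$.

We use vertex operators on the cylinder. There is a universal operator
$\rho=\exp(\sum_{n>0}r_nL(n))$ such that, in any VOA,
\begin{equation}\label{coord}
\rho\,Y(a,z)\rho^{-1}=Y(e^{zL(0)}\rho a,e^z-1),
\end{equation}
see \cite{Z}, \cite{H}. On a module we put
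$X(a,z)=Y(e^{zL(0)}\rho a,e^z)=\sum_d a[d]e^{dz}$.
Then $a[d]$ raises weights by $d$, $\omega[0]=L(0)-c/24$ and $\omega[1]=L(-1)$.
For small $z>0$, matrix coefficients satisfy
\begin{equation}\label{assoc}
X(a,z)X(b,0)=X(Y(a,z)b,0).
\end{equation}
For a finite sum $\varphi=\sum\varphi_de^{-dz}$ put
$b[\varphi]=\sum\varphi_db[d]$. The commutator formula becomes
\begin{equation}\label{comm}
[\,b[\varphi],X(a,0)]=X(b[\varphi]\cdot a,0),\qquad\mbox{where}\quad
b[\varphi]\cdot a=\sum_{j\geq0}\frac{\varphi^{(j)}(0)}{j!}\,b_{(j)}a .
\end{equation}
For $k\geq1$ let $X_k(a,z)=X(k^{-L(0)}a,z/k)$, acting on $U$. We write $N'$
for the graded dual of a graded space $N$, and $\overline N$ for its completion.

\begin{thm}[Li \cite{L2}]\label{PW}
The functionals $a\mapsto\langle u',X_k(a,0)u\rangle$ define an injection
$U'\otimes U\to U^*$. Its image consists of the $f$ with the following property.
Each $f(Y(a,z)b)$ is the Laurent expansion of a rational function of $e^{z/k}$
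with poles only at $0,1,\infty$, and for fixed $a$ the orders of the poles at
$0$ and $\infty$ are bounded independently of $b$.
\end{thm}

Indeed, after the change of variable (\ref{coord}), these $f$ form Li's regular
representation. It is a weak $U\otimes U$-module, and the multiplicity of
$U\otimes U$ in it is the fusion rule of type $\binom{U}{U\,U}$, which is one.

Let $N_1,N_2$ be ordinary modules of a VOA $P$. Call a linear map
$F:N_1\to\overline{N_2}$ {\it local} if for each $a\in P$ some power of $x-1$
kills $[Y(a,x),F]$. By Dong's lemma it is enough to check this for generators of
$P$. Locality is the $Q(1)$-compatibility condition of \cite{HL}.

\begin{thm}[Huang and Lepowsky \cite{HL}]\label{loc}
The local maps form a weak $P$-module $\Loc(N_1,N_2)$, in which
$a_{(j)}F=\Res_x(x-1)^j[Y(a,x),F]$ for $j\geq0$. The homomorphisms from an
ordinary module $N$ to $\Loc(N_1,N_2)$ are the maps $w\mapsto\CY(w,1)$, where
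$\CY$ is an intertwining operator of type $\binom{N_2}{N\,N_1}$.
\end{thm}

\section{Symmetric orbifolds}
Let $\Sigma_n$ be the symmetric group, $W=U^{\otimes n}$ and $P_n=W^{\Sigma_n}$.
For $g\in\Sigma_n$ let $T_g$ be the unique irreducible $g$-twisted $W$-module.
The VOA $P_n$ satisfies Condition $C_2$ by \cite{R} (see also \cite{M3}). Hence
its weak modules are completely reducible \cite{Mc2}, \cite{ABD}.
Its module category is the Drinfeld center of $\Sigma_n$-graded vector spaces,
twisted by a $3$-cocycle \cite{DNR}. The cocycle is trivial because the central
charge of $U$ is divisible by $24$ \cite{EG}. In this category $W$ is the
algebra of functions on $\Sigma_n$, and its modules are the direct sums of the
$T_g$ \cite{Mc1}. In particular every irreducible $P_n$-module occurs in some
$T_g$.

\begin{prn}\label{An}
The space $\CA_n=\oplus_{g\in\Sigma_n}T_g$ is an associative algebra in the
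category of $P_n$-modules, extending $W$, and $\Sigma_n$ acts on it by
automorphisms. Its product $Y$ maps $T_g\otimes T_h$ to $T_{gh}\{z\}$, and
$gT_h=T_{ghg^{-1}}$. Moreover:
\begin{itemize}
\item[{\rm (1)}] $\CA_n^{\Sigma_n}$ is a VOA, and $g$ acts on $T_g$ as
$e^{\pm2\pi\imath L(0)}$, with a sign fixed by convention.
\item[{\rm (2)}] The sum of the $T_g$ with $g\in\Sigma_l\times\Sigma_{n-l}$ is
equivariantly isomorphic to the algebra $\CA_l\otimes\CA_{n-l}$.
\item[{\rm (3)}] Let $C$ be a conjugacy class,
$Z_C=(\oplus_{x\in C}T_x)^{\Sigma_n}$, and $\pi_{h'}$ the projection to $T_{h'}$.
The operators $\pi_{h'}Y(\cdot,z)g$, for $g\in\Sigma_n$ with
$h'gh^{-1}g^{-1}\in C$, form a basis of the $P_n$-intertwining operators of type
$\binom{T_{h'}}{Z_C\,T_h}$.
\end{itemize}
\end{prn}

\pr
The group algebra $L=\C[\Sigma_n]$ is a commutative algebra with trivial twist
in the Drinfeld center, and so it is a VOA \cite{HKL}. Put $\CA_n=W\boxtimes L$,
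with $\Sigma_n$ acting through $W$. This gives the first assertions and (1). The
product induces isomorphisms $T_g\boxtimes_WT_h\to T_{gh}$.

For a subgroup $H$, two associative products on $\oplus_{g\in H}T_g$ with this
last property differ by a $2$-cocycle $\kappa$ of $H$. The product determines
the action of $H$, since the braiding turns the product of $a\in T_g$ and $b$
into the product of $gb$ and $a$. If $g$ and $h$ commute, $\kappa$ changes the
action of $g$ on $T_h$ by the factor $\kappa(g,h)/\kappa(h,g)$. By Schur's
description of $H^2(\Sigma_n,\C^\times)$ and the K\"unneth formula, the
values of this factor on pairs of disjoint transpositions determine the class of
$\kappa$ for $H=\Sigma_l\times\Sigma_{n-l}$. For $H=\Sigma_n$ with $n\geq4$,
the value $-1$ occurs. So, replacing $L$ by a twisted group algebra if
necessary, we may assume that $(34)$ fixes the lowest weight line of $T_{(12)}$.
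The two algebras in (2) then differ by a coboundary.

The functor $W\boxtimes-$ is monoidal and left adjoint to restriction. We have
$W\boxtimes Z_C\cong\oplus_{x\in C}T_x$ and
$W\boxtimes T_h\cong\oplus_{g}T_{ghg^{-1}}$, where the $g$-th projection extends
$u\mapsto gu$. Hence
$\Hom_{P_n}(Z_C\boxtimes T_h,T_{h'})
=\oplus_{x,g}\Hom_W(T_x\boxtimes_WT_{ghg^{-1}},T_{h'})$, which gives (3).
\prend

Using (2) we fix embeddings $\CA_1\subset\CA_2\subset\cdots$. For a set $I$ of
$l$ positive integers, let $\CA_I$ be the corresponding translate of $\CA_l$.
By (2), each bijection $\{1,\dots,l\}\to I$ induces an isomorphism
$\CA_l\to\CA_I$, and the algebras of disjoint sets commute and generate their
tensor product. So $T_h$ is a tensor product over the cycles of $h$, fixed
points included.

By \cite{BDM}, the twisted module of the cycle $(1\cdots k)$ is a copy $U^k$ of
$U$ on which the $k$ tensor factors act by the fields $X_k(a,z+2\pi\imath j)$,
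$j\in\Z/k\Z$. Each irreducible $L(\frac12,0)$-module has a basis of monomials in
a free fermion. Decomposing $U$ under $e_1,\dots,e_{48}$, we obtain a basis of
each $U^k$. Let $\CB$ be the disjoint union of these bases. If $\al\in\CB$ lies
in $U^k$ and has weight $n$ in $U$, we define its {\it length} and {\it energy}
by
$$|\al|=k,\qquad \en_\al=(n-1)/k .$$
Its weight in the twisted module is $|\al|+\en_\al$. A {\it block} consists of
the basis vectors with a given length and a given energy modulo $\Z$. We order
each block by increasing energy. We call $\al$ {\it integral} if
$\en_\al\in\Z$, and we write $o$ for the vacuum vector of $U^1$. Then:
\begin{equation}\label{gap}
\begin{array}{l}
\mbox{$\en_o=-1$, and every other integral vector has energy at least $1$;}\\
\mbox{for $k,l\geq1$ there are $d_{kl}\geq2$ vectors of length $k$ and energy $l$.}
\end{array}
\end{equation}

Put $\CT_l=\CA_l^{\Sigma_l}$ and $\CT=\oplus_{l\geq0}\CT_l$, so that $\CT_0=\C$
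and $\CT_1=U$. By Proposition \ref{An}(1), the symmetrized monomials in the
integral vectors form a basis of $\CT$. For $a\in\CT_l$ let $a_I$ be its image in
$\CA_I$. Let $[a]_n\in\CA_n^{\Sigma_n}$ be the sum of the $a_I$ over the
$l$-subsets $I$ of $\{1,\dots,n\}$. Define a product on $\CT$ by
\begin{equation}\label{IK}
Y(a,z)b=\sum_{l}\ \sum_{I\cup J=\{1,\dots,l\}}Y(a_I,z)b_J ,
\end{equation}
where the $l$-th term is placed in $\CT_l$. The maps $[\ ]_n$ preserve products
and are jointly injective, so $\CT$ is a vertex algebra. Since $[o]_n=n\1$, the
element $o\in\CT_1$ is central and killed by $L(-1)$. The element
$\omega\in\CT_1$ is a conformal vector with central charge $24\,o$.

\begin{dfn}
For $t\in\C$ put $V^{(t)}=\CT/(o_{(-1)}-t)\CT$.
\end{dfn}

For a monomial $a\in\CT_l$, the vector $o_{(-1)}a$ is $la$ plus a nonzero
multiple of the monomial with one more factor $o$. So the monomials without a
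factor $o$ give a basis of $V^{(t)}$. By (\ref{gap}), $V^{(t)}$ is a VOA of
central charge $24t$ whose graded dimension is the product in (\ref{char}). The
first equality in (\ref{char}) is the limit $p\to q$ of the identity
$j(p)-j(q)=(p^{-1}-q^{-1})\prod_{k,l\geq1}(1-p^kq^l)^{d_{kl}}$ \cite{B}, since
$q\,dj/dq=-E_4^2E_6/\Delta$.

\vspace{2mm}
Let $\g=\oplus_{d\in\Z}\g_d$, $\g_d=\{b[d]:b\in U\}$, be the Lie algebra of modes
of $U$. The span $\g_+$ of the $b_{(j)}$ with $j\geq0$ is the annihilator of
$\1\in U$ in $\g$. By (\ref{IK}), for $b\in\CT_1$ and $j\geq0$ the operator
$b_{(j)}$ preserves $\CT_l$ and acts on it as $([b]_l)_{(j)}$. So $\g$ acts
on every $V^{(t)}$-module through $\CT_1$, and on $\CA_n$ through $[\ ]_n$.
The dot action (\ref{comm}) of $\g$ on $\CT$ satisfies $\g\cdot a=\g_+a$.
Formula (\ref{IK}) also shows, by induction on the number of factors, that
$[U]_n$ generates $P_n$.

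For $\al,\be$ in one block, let $E_{\al\be}$ be the matrix unit sending $\be$ to
$\al$, and put $N_\al=E_{\al\al}$. Let $\G_d$ consist of all infinite linear
combinations of the $E_{\al\be}$ with $\en_\al-\en_\be=d$, and put
$\G=\oplus_{d\in\Z}\G_d$. The actions on the $U^k$ give a homomorphism
$\g\to\G$.

\begin{lmm}\label{dense}
An element of $\G_d$ agrees, on any given finite set of entries, with an element
of $\g_d$. If it kills $o$, the latter can be chosen in $\g_+$.
\end{lmm}

\pr
The entries of $b[d]$ are matrix coefficients of the operators $kX_k(b,0)$. We
must show that these are linearly independent as functionals of $b$. For fixed
$k$ this is Theorem \ref{PW}. Suppose $\sum f_k=0$, where $f_k$ is a sum of
matrix coefficients of $X_k$, and take the least $k$ with $f_k\neq0$. Among the
functions $f_l(Y(a,z)b)$, only the one with $l=k$ can have a pole at
$z=2\pi\imath k$. Its polar coefficients there are the $f_k(a_{(j)}b)$ with
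$j\geq0$. So $f_k=0$, a contradiction. For the last assertion, add the entries
of degree $d$ in the column of $o$ to the finite set.
\prend

Call a $\G$-module {\it continuous} if, for each vector $v$ and each $d$, the
vector $\xi v$ depends on only finitely many entries of $\xi\in\G_d$.
By Lemma \ref{dense}, submodules and homomorphisms of continuous modules are the
same for $\G$, for $\g$, and for the span of the matrix units. In particular,
suppose that $N$ is continuous with finite-dimensional weight spaces and carries
operators $X(a,0)$ satisfying (\ref{comm}), for $a$ in a $\g_+$-stable space
$Z$. Their matrix coefficients span a subspace of $Z^*$, which is a quotient of
the continuous $\G$-module $N'\otimes N$.

Let $\la:\CB\to\N$ have finite support and be weakly decreasing along each block,
and let $F_\la$ be the irreducible $\G$-module of highest weight $\la$.
By Schur--Weyl duality, the $F_\la$ with $\sum|\al|\la_\al=n$ are the irreducible
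summands of the $T_h$, $h\in\Sigma_n$. So they are the irreducible
$P_n$-modules.

\vspace{2mm}
Finally we describe the twist fields. Let $Z^2\subset\CT_2$ and
$Z^3\subset\CT_3$ be the spans of the integral vectors of length $2$ and $3$,
and let $Z^4=\Sym^2Z^2\subset\CT_4$. Each is irreducible under $\g_+$.
If $i$ lies in a $k$-cycle of $h$, the bijection $1\mapsto i$,
$2\mapsto h(i),\dots$ carries $\al\in U^k$ to a vector $\al_i$ in the tensor
factor of that cycle. By Proposition \ref{An}(1),
\begin{equation}\label{phase}
\al_{h(i)}=e^{\pm2\pi\imath\en_\al}\al_i .
\end{equation}
Let $|\ga|=|\al|+|\be|$ and $i\neq j$. Define $J_{ij}:T_h\to T_{(ij)h}$ to be zero
unless $i$ and $j$ lie in distinct cycles of lengths $|\al|$ and $|\be|$. In that
case it replaces the factor $\al_i\otimes\be_j$ by $\ga_i$ and kills the
monomials without this factor. Let $K_{ij}$ be the reverse replacement.
The {\it join} and {\it split} operators on $\CA_n$ are
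$$J^\ga_{\al\be}=\sum_{i\neq j}J_{ij},\qquad K_\ga^{\al\be}=\sum_{i\neq j}K_{ij}.$$
By (\ref{phase}), exchanging $\al$ and $\be$ multiplies each by a root of
unity, which is $1$ if $\ga$ is integral. By equivariance and Proposition
\ref{An}(2), there are functionals $\phi_\Theta$ on $Z^2$, independent of $n$,
such that
\begin{equation}\label{twist}
X([w]_n,0)=\sum_\Theta\phi_\Theta(w)\,\Theta\qquad(w\in Z^2).
\end{equation}
Here $\Theta$ runs over the nonzero join and split operators, with the pair
$\{\al,\be\}$ unordered.

\begin{lmm}\label{phi}
The nonzero $\phi_\Theta$ are linearly independent, and $\phi_\Theta\neq0$
whenever $\al\neq\be$.
\end{lmm}

\pr
We treat joins; splits are the same with $h$ and $h'$ exchanged. Let
$n=|\al|+|\be|$, let $h=c_1c_2$ have two cycles of lengths $|\al|,|\be|$ through
$i,j$, and put $h'=(ij)h$. Up to a nonzero factor, $\phi_\Theta(w)$ is the
coefficient of $\ga_i$ in $X([w]_n,0)(\al_i\otimes\be_j)$. So the $\phi_\Theta$
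are weight vectors of distinct weights for $\G$, which proves the first claim.

The support of $c_1$ is an interval of the cycle $h'$, so
$\langle h'\rangle\cap\langle c_1,c_2\rangle=1$. By Proposition \ref{An}(3), the
operators $x\,\pi_{h'}Y(\cdot,z)\,y$ with $x\in\langle h'\rangle$ and
$y\in\langle c_1,c_2\rangle$ are linearly independent. They remain so on
$[Z^2]_n$, which generates the irreducible module $Z_C$ of the class of
transpositions. Decomposing into characters and using (\ref{phase}), we see that
the $\G$-linear map $\ga^*\otimes\al\otimes\be\mapsto\phi_\Theta$ (normalized
as the above coefficient) is nonzero on every triple of blocks. Its kernel is
therefore zero, or, if the blocks of $\al$ and $\be$ coincide, it may consist of
the symmetric tensors or of the skew ones. It cannot contain
$\ga^*\otimes\al\otimes\be$ with $\al\neq\be$.
\prend

\section{Formal power series}
For the rest of the paper we use the following data: \\
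(A1) $t\in\C$, and $M=\oplus_{n\geq0}M_{r+n}$ is a $V^{(t)}$-module with
$M_r\neq0$; \\
(A2) $v\in M$ and $v'\in M'$ are homogeneous, and
$f(a)=\langle v',X(a,0)v\rangle$ for $a\in\CT$.

\vspace{2mm}
For a word $A=(a_1,z_1)\cdots(a_p,z_p)$ with $a_i\in U$, put
$$\langle A\rangle=Y(a_1,z_1)\cdots Y(a_p,z_p)\1\ \in\
U[[z_1,\dots,z_p]][(z_i-z_j)^{-1}],$$
computed in the VOA $U$. It does not depend on the order of the letters, and
\begin{equation}\label{ward}
b[\varphi]\cdot\langle A\rangle=\sum_{i}\sum_{j\geq0}
\frac{\varphi^{(j)}(z_i)}{j!}\langle\cdots(b_{(j)}a_i,z_i)\cdots\rangle .
\end{equation}
We apply $f$ to $\langle A\rangle$ by means of $U=\CT_1$. For two words put
$$f_2\langle A;B\rangle=f(\langle A\rangle\otimes\langle B\rangle+
\langle B\rangle\otimes\langle A\rangle),\qquad
G\langle A;B\rangle=f\langle AB\rangle+f_2\langle A;B\rangle,$$
using $\Sym^2U\subset\CT_2$. Let $\CQ$ be the ring of meromorphic functions
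generated by the $z_i$, the $e^{sz_i}$ with $s\in\C$, and the
$(e^{z_i}-e^{z_j})^{-1}$. We consider only expressions with at most $48$
letters; ten will be enough.

\begin{lmm}\label{mero}
The series $f\langle A\rangle$ and $f_2\langle A;B\rangle$ are expansions of
functions in $\CQ$. The function $G\langle A;B\rangle$ is unchanged when
$2\pi\imath$ is added to all the variables of $A$.
\end{lmm}

\pr
We prove this for all $v,v'$ at once. By (\ref{comm}), the functional
$a\mapsto f(b[d]\cdot a)$ is again a sum of matrix coefficients of $M$. By
Hermite interpolation, there is a $\varphi$ with prescribed finite jets at all
the $z_i$ and with coefficients in
$\C[e^{\pm z_i},(e^{z_i}-e^{z_j})^{-1}]$. These coefficients are periodic. So by
(\ref{ward}) the assertions are preserved when one $a_i$ is replaced by
$b_{(j)}a_i$ with $j\geq0$. By Lemma \ref{dense}, $U=\g_+e_i$. We may therefore
assume that the letters of $AB$ are $(e_1,z_1),\dots,(e_p,z_p)$.

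Let $u,u'\in\CT_1$ be the products, in $U$, of the $e_i$ in $A$ and in $B$. Since
the $e_i$ commute, our series are obtained from their values at $z=0$ by applying
$\exp(\sum z_i(e_i)_{(0)})$. By (\ref{comm}), each has the form
$$\langle v',\,e^{\sum z_ie_i[0]}\,X(y,0)\,e^{-\sum z_ie_i[0]}\,v\rangle$$
with $y\in\CT$. The $e_i[0]$ commute and preserve the finite-dimensional weight
spaces, so this is an exponential polynomial. For $G$ we have $y=u_{(-1)}u'$,
computed in $\CT$. The fields of $u$ and $u'$ commute, so
$X(y,0)=X(u,0)X(u',0)$. The operator $D=\sum_{i\in A}e_i[0]$ commutes with
$X(u',0)$, and $[D,u[d]]=d\,u[d]$. Hence $e^{2\pi\imath D}$ commutes with
$X(y,0)$.
\prend

The Laurent coefficients of $f\langle A\rangle$ along a hyperplane $z_i=z_j$ are
given by the operator product in $U$. The function $f_2\langle A;B\rangle$ has no
pole along $z_i=z_j$ when $i$ belongs to $A$ and $j$ to $B$. Both statements hold
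near the origin, and so on the whole hyperplane. We now study the translated
hyperplanes. Write $[x^l]$ for a Laurent coefficient at $x=0$. For $n\in\Z$ put
$$R_nf\langle A\rangle=\frac1{12}\,[x^{-4}]\,
f\langle(\omega,w+2\pi\imath n+x)(\omega,w)A\rangle .$$

\begin{lmm}\label{sheet}
The function $R_nf\langle A\rangle$ is independent of $w$, lies in $\CQ$, equals
$R_{-n}f\langle A\rangle$, and has period $2\pi\imath n$ in each variable.
For $j\geq0$,
\begin{equation}\label{polar}
[y^{-j-1}]\,f\langle(a,z+2\pi\imath n+y)(b,z)B\rangle
=R_nf\langle(a_{(j)}b,z)B\rangle .
\end{equation}
\end{lmm}

\pr
For generic values of the other variables, we compute the coefficient of
$x^{-4}y^{-j-1}$ in
$$G\langle(\omega,w+x)(a,z+2\pi\imath n+y)A\,;\,(\omega,w)(b,z)B\rangle$$
in two ways. In the first we begin by extracting $x^{-4}$. In the second we
shift the first word by $-2\pi\imath n$ and begin by extracting $y^{-j-1}$.
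In neither does $f_2$ contribute. Writing $A^-$ for $A$ shifted by
$-2\pi\imath n$, we obtain
$$[y^{-j-1}]\,f\langle(a,z+2\pi\imath n+y)(b,z)AB\rangle
=R_{-n}f\langle(a_{(j)}b,z)A^-B\rangle .$$
For $a=b=\omega$ and $j=3$, this says that $R_nf\langle AB\rangle$, formed at the
point $z$, equals $R_{-n}f\langle A^-B\rangle$, formed at $w$. This gives the
independence of $w$. Taking $A$ empty gives $R_n=R_{-n}$ and (\ref{polar}), and
taking $A$ to be one letter gives the periodicity. Finally, for each $w$, a power
of $\prod_i(e^{z_i}-e^w)$ times $R_nf\langle A\rangle$ lies in $\CQ$. As $w$
varies, these powers generate the unit ideal.
\prend

By the operator product, $R_nf\langle A\rangle$ is the value on
$\langle A\rangle$ of the functional $R_nf:a\mapsto R_nf\langle(a,0)\rangle$ on
$U$. Adding two letters $\omega$ to the word and extracting a coefficient, we
see that Lemma \ref{sheet} also holds with $R_lf$ in place of $f$. We have
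$R_0f=f|_U$ and $R_lR_nf=R_nR_lf$, and $R_{l+n}R_nf=R_lR_nf$ by periodicity.
Euclid's algorithm gives
\begin{equation}\label{gcd}
R_lR_n=R_{\gcd(l,n)}\quad\mbox{on the span $\CF$ of the $R_nf$.}
\end{equation}

\begin{lmm}\label{finite}
The space $\CF$ is finite-dimensional. For each $g\in\CF$ there is $C$ such that,
for all $a,b\in U$, we have $g\langle(a,z)(b,0)\rangle=O(e^{C|z|})$ as
$z\to\pm\infty$ on the real line.
\end{lmm}

\pr
Let $I$ be the set of $u\in U$ such that $u[d]$ kills $v$ and $v'$ for
$|d|\leq3$. The weight spaces of $M$ are finite-dimensional, so $I$ has finite
codimension. Hence there is $D>2$ such that every homogeneous $a$ of weight at
least $D$ is the top component of some $u\in I$. Put $s=\wt\,v'-\wt\,v$. The
functional $g=f|_U$ satisfies
\begin{equation}\label{kill}
g\circ L(-1)=sg,\qquad g(u[d]\cdot U)=0\quad(u\in I,\ |d|\leq3).
\end{equation}
Apply $f$ to (\ref{ward}) for the word $(a,z)(b,0)$, and take polar parts at
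$z=2\pi\imath n$. Since $\varphi$ is periodic and the $a_{(j)}b$ span $U$,
formula (\ref{polar}) shows that $R_n$ commutes with the dot action of $\g$.
So (\ref{kill}) holds for all $g\in\CF$.

By skew symmetry, $a_{(1)}\omega\in(\wt\,a)a+L(-1)U$. Let $\wt\,a\geq D$ and
take $u$ as above. The relation $g(u[e^z-1]\cdot\omega)=0$ expresses $g(a)$
through values of $g$ in lower weights. Hence $\CF$ is finite-dimensional.

Next put $F(a,b)=g\langle(a,z_1)(b,z_2)\rangle$ and $y=e^{z_2-z_1}$. We claim
that all the $F(a,b)$ lie in the module over
$\C[y,(1-y)^{-1}]\langle\partial_{z_1},\partial_{z_2}\rangle$ generated by those
with $\wt\,a,\wt\,b<D$. We use induction on $\wt\,a+\wt\,b$. If $\wt\,a\geq D$,
apply (\ref{ward}) and (\ref{kill}) to $u[\varphi]$ and the word
$(\omega,z_1)(b,z_2)$, with
$$\varphi(z)=(e^{z-z_1}-1)(e^{z-z_1}-y)^2 .$$
All derivatives of $\varphi$ at $z_1$ and $z_2$ are polynomials in $y$. Also
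$\varphi(z_1)=\varphi(z_2)=\varphi'(z_2)=0$ and $\varphi'(z_1)=(1-y)^2$. So
$(1-y)^2F(a_{(1)}\omega,b)$ is a $\C[y]$-linear combination of terms of lower
total weight, as required. If $\wt\,b\geq D$, we argue in the same way with
$\varphi(z)=(e^{z_2-z}-1)(e^{z_2-z}-y)^2$.

The finitely many generators lie in $\CQ$, and our ring preserves bounds on
the exponents at $y=0$. This gives the estimate as $z\to+\infty$. Exchanging
$a$ and $b$ gives it as $z\to-\infty$.
\prend

\noindent{\bf Theorem A}\quad{\it
The action of $\g$ on $M$ extends uniquely to a continuous action of $\G$.}

\pr
By (\ref{gcd}), the $R_n$ are commuting idempotents on $\CF$. On each joint
eigenspace, the $n$ with $R_n=1$ form a subgroup $k\Z$. Write
$f|_U=\sum_{k\geq0}f_k$ accordingly; this is a finite sum. For $a\in U$, the
sequence $n\mapsto R_nf_0(a)$ is an exponential polynomial in $n$ that vanishes
for $n\neq0$. So it vanishes at $n=0$, and $f_0=0$.

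Let $k\geq1$. The function $f_k(Y(a,z)b)=f_k\langle(a,z)(b,0)\rangle$ has period
$2\pi\imath k$, so it is a rational function of $e^{z/k}$. By (\ref{polar}), it
has no poles outside $2\pi\imath k\Z$. By Lemma \ref{finite} and Theorem
\ref{PW}, $f_k$ is a finite sum of matrix coefficients of $X_k$. Because
$f_k\circ L(-1)=sf_k$, they are entries of degree $s$. Thus
$\langle v',\xi v\rangle$ depends on only finitely many entries of $\xi\in\g_s$.
By Lemma \ref{dense} the action extends uniquely, and it preserves brackets by
continuity.
\prend

So $M=\oplus M[m]$, where $M[m]$ is the generalized joint eigenspace on which
each $N_\al$ has eigenvalue $m_\al\in\C$. Let $\CM$ be the set of $m$ with
$M[m]\neq0$. Each $m\in\CM$ has finite support. The actions of $o[0]$ and
$\omega[0]$ give
\begin{equation}\label{weight}
\sum_\al|\al|m_\al=t,\qquad
\wt(m):=\mbox{weight of }M[m]=t+\sum_\al\en_\al m_\al .
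\end{equation}

Matrix units with equal or adjacent indices have degrees between $-2$ and $2$.
So all but finitely many of them kill $v$. Hence $E_{\al\be}v=0$ when $\al$ and
$\be$ both lie outside some finite set. For fixed $\al$ and almost all $\be$ we
also have $E_{\al\be}v=0$, since the weights of $M$ are bounded below. The same
argument applies to $v'$. So there is a finite set $S\subset\CB$ with
\begin{equation}\label{supp}
E_{\al\be}v=0\ \mbox{ if }\be\notin S,\qquad
v'E_{\al\be}=0\ \mbox{ if }\al\notin S .
\end{equation}

\section{Twist fields}
For a diagonal element $H\in\G_0$, write $H(\al)$ for its eigenvalue on $\al$,
and put $H(m)=\sum m_\al H(\al)$.

\begin{lmm}\label{bounded}
There is a family of diagonal elements $H\in\G_0$ with these properties.
\begin{itemize}
\item[{\rm (1)}] If $\al,\be$ lie in one block and $\en_\al\neq\en_\be$, then
$H(\al)\neq H(\be)$ for some $H$.
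\item[{\rm (2)}] For each $H$ there is $C$ such that $|H(m'-m)|\leq C$ whenever
some $X(w,0)$ with $w\in Z^2$ has a nonzero component $M[m]\to M[m']$.
\end{itemize}
\end{lmm}

\pr
Fix $e=e_i$ and let $\psi$ be the corresponding free fermion. For a skew-adjoint
operator $P\in\C[e^{\pm z}]\langle\partial\rangle$, the integral of the bilinear
$\frac12:(P\psi)\psi:$ is an element of $\g$, whose commutator with $\psi$ is
$P\psi$. For $d=\pm1$ and an odd polynomial $g(x)$, let $P_d(g)\in\g_d$ be the
element attached to $e^{-dz/2}g(\partial)e^{-dz/2}$. On $U^k$ the fermion modes
$\psi_s$ have $s\in\frac1k\Z$ or $s\in\frac1k(\Z+\frac12)$, according to the
summand, and $\{\psi_s,\psi_{s'}\}=\de_{s+s',0}$. There
\begin{equation}\label{bil}
P_d(g)=\sum_{s>0}g(s)\,\psi_{-s-d/2}\psi_{s-d/2}.
\end{equation}
For an even polynomial $g$ with $g(0)=0$, put $Q(g)=[P_{-1}(x),P_1(g/x)]$. Up to
a central term it is attached to $g(\partial+\frac12)-g(\partial-\frac12)$, and
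$$Q(g)=\sum_{s>0}g(s)H_s,\qquad
H_s=\psi_{1/2-s}\psi_{s-1/2}-\psi_{-s-1/2}\psi_{s+1/2}.$$
We set $H_s=0$ on the summands where these modes do not occur. The $H_s$ are
diagonal and $|H_s(\al)|\leq1$. Our family consists of the $H_s$ for all $s$ and
all $e_i$. Since $e[0]=\frac12Q(x^2)$ up to a central term and
$\omega=\sum e_i$, we have (1).

For (2), choose $w_0\in U$ of odd weight that is a highest weight vector of a
copy of $L(\frac12,\frac1{16})$ for $e$. The parity can be adjusted by applying
$(\omega-e)_{(0)}$. Viewed in $U^2$, the vector $w_0$ lies in $Z^2$. On this
copy the fermion modes of $U^2$ run through $\frac12\Z$. The dot action of a
bilinear is the sum of a part involving the half-odd modes, which kills their
vacuum, and a part involving the integral modes. So it preserves the Fock space
$R\subset Z^2$ generated from $w_0$ by the integral modes.

The space $R$ is the spin representation attached to $z^{-1/2}\C((z))$ with the
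residue pairing, and $\partial$ is invertible on $z^{-1/2}\C((z))$. So the
operators $\partial^j$, for all odd $j\in\Z$, give operators $Q_j$ on $R$ of
degree $j$. In the basis $\partial^nz^{-1/2}$ the pairing is
$(-1)^n\de_{n+n',0}$ and $\partial$ is the shift. The boson--fermion
correspondence of type B \cite{DJKM} therefore gives
$$[Q_{-j},Q_l]=\tfrac j2\,\de_{jl},\qquad R=\C[Q_1,Q_3,\dots]w_0 .$$
Likewise $P_d(g)$ is defined on $R$ for all odd $g\in\C((x^{-1}))$. We fix its
additive constant by $[Q_1,P_d(g)]=dP_d(g)$, which agrees with the dot action
when $g$ is a polynomial. Then
$$[Q_j,P_d(g)]=P_d(D_jg),\qquad D_j(x)=(x+d/2)^j-(x-d/2)^j .$$
There is no central term, since both sides are eigenvectors of ${\rm ad}\,Q_1$
with eigenvalue $d\neq0$. Put
$$E_d(p)=\sum_{l\ {\rm odd}}p^{-l-1}P_d(x^l)w_0 .$$
The terms with $l<-1$ vanish, and the term with $l=-1$ is $-w_0/(2d)$. For $j>0$
we have $Q_{-j}E_d(p)=D_{-j}(p)E_d(p)$. So $E_d(p)$ is a scalar series times
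$\exp(\sum_{j>0}2D_{-j}(p)Q_j/j)w_0$. With $g_p(x)=\log(1-x^2/p^2)$ we have
$$\sum_{j>0,\ {\rm odd}}\frac2jD_{-j}(p)x^j
=d\bigl(g_p(x+\tfrac12)-g_p(x-\tfrac12)\bigr).$$
Hence, for a nonzero series $\kappa_d(p)\in\C[[p^{-1}]]$,
\begin{equation}\label{vertex}
E_d(p)=\kappa_d(p)\exp(d\,Q(g_p))\cdot w_0 .
\end{equation}

Suppose that $X(w_0,0)$ has a nonzero component $M[m]\to M[m']$, and put
$h_s=H_s(m'-m)$. The matrix coefficients between these two spaces, restricted to
$R$, form a nonzero finite-dimensional space that is stable under the $Q(g)$. It
contains a joint eigenvector $\chi$, with eigenvalues $\sum h_sg(s)$. Since the
$Q(g)$ generate $R$ from $w_0$, we may assume $\chi(w_0)=1$. By (\ref{vertex}),
$$\chi(E_d(p))=\kappa_d(p)\prod_{s>0}(1-s^2/p^2)^{dh_s}.$$
On the other hand, by (\ref{comm}), Theorem A and (\ref{bil}), the number
$\chi(P_d(g)\cdot w_0)$ is a fixed finite linear combination of values of the
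polynomial $g$. So $\chi(E_d(p))$ is a rational function of $p$ with at most
simple poles. Divide it by the corresponding function for one fixed pair
$(m,m')$ and look at the order at $p=s$. It follows that $h_s$ lies in a fixed
coset of $\Z$ and that the real part of $dh_s$ is bounded below. Using both signs
of $d$, we see that $h_s$ is bounded.

Finally, by Lemma \ref{dense} every $w\in Z^2$ equals $\xi\cdot w_0$ for some
$\xi\in\g$. Then $X(w,0)=[\xi,X(w_0,0)]$, and $\xi$ changes $H_s(m)$ by at
most $2$.
\prend

Let $Z\subset\CT$ be the span of the $w_{(j)}w'$ with $w,w'\in Z^2$ and
$j\in\Z$. By (\ref{assoc}), Lemma \ref{bounded}(2) also holds for $Z$. By
(\ref{IK}), $Z\subset\Sym^2U\oplus Z^3\oplus Z^4$. The space $Z$ is stable under
$\g_+$, and hence under the operators that count cycles of length $2$ and of
length $3$. So it is the direct sum of its intersections with these three
spaces, and $Z\cap Z^l$ is $0$ or $Z^l$ for $l=3,4$. We let $\CT$ act on
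$\CA_n$ through $[\ ]_n$.

\begin{lmm}\label{standard}
Suppose $l=2$ or $Z^l\subset Z$. Then $f|_{Z^l}$ is a finite sum of functionals
$w\mapsto\langle u',X(w,0)u\rangle$ with $u\in\CA_n$ and $u'\in\CA_n'$, for
various $n$.
\end{lmm}

\pr
Let $N\subset(Z^l)^*$ be the $\G$-module of matrix coefficients of $M$. For
$\al\neq\be$, the matrix unit $E_{\al\be}$ is locally nilpotent on $N$. If
$\en_\al\neq\en_\be$, this follows from Lemma \ref{bounded}. If
$\en_\al=\en_\be$, then $E_{\al\be}$ is already nilpotent on each weight space of
$M$. Hence $N_\al-N_\be$ is semisimple on $N$ with integer eigenvalues, and by
(\ref{supp}) so is $N_\al$. It is thus enough to treat a weight vector
$\chi\in N$.

We use the standard presentation of $F_{\la'}'\otimes F_\la$ \cite{PRV}. This
module is generated by the product $y$ of the lowest and highest weight vectors.
The defining relations say that $y$ has weight $\la-\la'$ and that
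$$E_{\be\al}^{\la_\al-\la_\be+1}y=E_{\al\be}^{\la'_\al-\la'_\be+1}y=0
\qquad\mbox{for adjacent }\al<\be .$$
Almost all of these matrix units kill $\chi$, and the others act nilpotently on
it. So we can choose $\la$ and $\la'$, with large gaps on a finite initial part
of $\CB$, such that $\chi$ satisfies the relations. Since $\sum|\al|N_\al$ kills
$N$, the modules $F_\la$ and $F_{\la'}$ are direct summands of some $T_h$ and
$T_{h'}$ with $h,h'$ in the same group $\Sigma_n$. Thus $\chi$ is a matrix
coefficient of a map
$$\CX:Z^l\to\Hom(T_h,\overline{T_{h'}})\quad\mbox{with}\quad
[\xi,\CX(w)]=\CX(\xi\cdot w)\quad(\xi\in\g).$$

Put $\CY(w)=\CX(\rho^{-1}w)$. By (\ref{coord}), $\CY(w)$ satisfies the usual
commutator formula at the point $1$ with the fields of $[U]_n$. These generate
$P_n$, so $\CY$ is a $\g_+$-linear map $Z^l\to\Loc(T_h,T_{h'})$. By Theorem
\ref{loc} the target is a weak $P_n$-module, hence a direct sum of modules
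$F_\mu$. By Lemma \ref{dense}, $\CY$ commutes with every element of $\G$ that
kills $o$.

Let $w$ be a highest weight vector of $Z^l$. It follows that $\CY(w)$ is killed
by all $E_{\al\be}$ with $\al<\be$. For $\al\neq o$ it has the same eigenvalue of
$N_\al$ as $w$, and so $N_o$ acts on it by $n-l$. If $\CY\neq0$, then $n\geq l$,
and $\CY(w)$ generates a copy of $Z_C\cong Z^l\otimes\Sym^{n-l}U$. Here $C$ is
the class of $(12)$, $(123)$ or $(12)(34)$. So $\CY$ is the composite of
$[\ ]_n$ with a $P_n$-homomorphism $Z_C\to\Loc(T_h,T_{h'})$. Theorem \ref{loc}
and Proposition \ref{An}(3) now give the lemma.
\prend

Apply the lemma with $l=2$, together with (\ref{twist}) and Lemma \ref{phi}. We
find unique operators $\Theta$ on $M$, one for each nonzero $\phi_\Theta$, such
that $X(w,0)=\sum\phi_\Theta(w)\Theta$ for $w\in Z^2$. In each matrix
coefficient the sum is finite. In particular $J^\ga_{\al\be}$ and
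$K^{\al\be}_\ga$ act on $M$ when $\al\neq\be$. Let $\de_\al$ be the
characteristic function of $\al$. Comparing $\G$-weights, we see that these
operators shift $m$ by $\pm(\de_\ga-\de_\al-\de_\be)$. Since the weights of $M$
lie in one coset of $\Z$,
\begin{equation}\label{vanish}
J^\ga_{\al\be}=K^{\al\be}_\ga=0\ \mbox{ on $M$ unless }\
\en_\ga-\en_\al-\en_\be\in\Z .
\end{equation}

\begin{prn}\label{transfer}
There are finitely many $u_i\in\CA_{n_i}$ and $u_i'\in\CA_{n_i}'$, depending on
$v$ and $v'$, such that
$$\langle v',Fv\rangle=\sum_i\langle u_i',Fu_i\rangle$$
whenever $F$ is an element of $\G$, a product of two elements of $\G$, or a
product of two of the operators $\Theta$.
\end{prn}

\pr
Put $:\!E_{\al'\al}E_{\be'\be}\!:\ =E_{\al'\al}E_{\be'\be}-\de_{\al\be'}E_{\al'\be}$,
which is symmetric in its two factors. By (\ref{supp}), the functional
$\langle v',\cdot\,v\rangle$ is nonzero on only finitely many of these
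expressions and on finitely many matrix units. We match its values on the former
by matrix coefficients of modules $T_h=U^k\otimes U^l$. We then correct its
values on the latter by matrix coefficients of modules $U^k$, on which the
former vanish. This deals with the first two kinds of $F$. By (\ref{assoc}) and
(\ref{IK}), the resulting sum also agrees with $f$ on $U$ and on $\Sym^2U$.

Next add the sums given by Lemma \ref{standard} for those of $Z^3,Z^4$ that lie
in $Z$. A matrix coefficient between $T_h$ and $T_{h'}$ sees only operators
belonging to the class of $h'h^{-1}$, so the different sums do not interfere.
The total agrees with $f$ on $Z$. Formula (\ref{assoc}) holds on $M$ and, by
associativity, on $\CA_n$. So for $w,w'\in Z^2$ we get
$$\langle v',X(w,z)X(w',0)v\rangle=\sum_i\langle u_i',X(w,z)X(w',0)u_i\rangle$$
for small $z>0$, and hence for ${\rm Re}\,z>0$. On each side the coefficient of
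$e^{dz}$ is a finite linear combination of products
$\phi_\Theta(w)\phi_{\Theta'}(w')$. These are linearly independent by Lemma
\ref{phi}.
\prend

\section{Modules}
\begin{lmm}\label{rules}
The matrix units of the nonintegral blocks act on $M$ by zero. Let $m\in\CM$,
and let $\al\neq\be$ and $\ga$ denote integral vectors.
\begin{itemize}
\item[{\rm (1)}] {\rm (Move)} If $|\al|=|\be|$, $m_\be\neq0$ and $m_\al\neq-1$,
then $m+\de_\al-\de_\be\in\CM$.
\item[{\rm (2)}] {\rm (Join)} If $m_\al m_\be\neq0$, then
$m-\de_\al-\de_\be+\de_\ga\in\CM$ for almost all $\ga$ of length $|\al|+|\be|$.
\item[{\rm (3)}] {\rm (Split)} If $m_\ga\neq0$ and $|\ga|=k+1\geq2$, then
$m-\de_\ga+\de_\al+\de_\be\in\CM$ for all $\al$ of length $k$ and $\be$ of
length $1$ outside a finite subset of $\CB$.
\end{itemize}
\end{lmm}

\pr
Fix $v,v'$ and take the $u_i$ of Proposition \ref{transfer}. Call an element of
$\CB$ {\it new} if it is not a tensor factor of any monomial occurring in the
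$u_i$. Almost all elements are new.

Let $\ga$ have length $k+1$, integral or not. Take a new $\be$ of length $1$,
and let $\al\neq\be$ run over new vectors, one from each of the $k$ blocks of
length $k$. Apply $\sum_\al J^\ga_{\al\be}K_\ga^{\al\be}$ to one of the vectors
$u_i$. Since $\al$ and $\be$ are new, a term $J_{a'b'}K_{ab}$ can be nonzero only
if $b'=b$ and $a'$ lies in the new cycle through $a$. By (\ref{phase}), the sum
over the blocks cancels the terms with $a'\neq a$. What remains is
$k(k+1)N_\ga$. Hence
\begin{equation}\label{split}
\sum_\al\langle v',J^\ga_{\al\be}K_\ga^{\al\be}v\rangle
=k(k+1)\langle v',N_\ga v\rangle .
\end{equation}
Now $\frac1k\Z\cap\frac1{k+1}\Z=\Z$. So by (\ref{vanish}) a term on the left
vanishes unless $\al$ and $\ga$ are both integral. Thus $N_\ga=0$ on $M$ for
nonintegral $\ga$, which gives the first assertion. For integral $\ga$, take a
joint eigenvector $v\in M[m]$ and $v'$ with $\langle v',v\rangle=1$. Then
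(\ref{split}) gives (3).

Next let $\al\neq\be$ and $\al'\neq\be'$ be integral, with $|\al|=|\al'|=k$ and
$|\be|=|\be'|=l$. Let $\ga$ run over new vectors, one from each block of length
$k+l$. In $\sum_\ga K_\ga^{\al'\be'}J^\ga_{\al\be}u_i$, a term $K_{a'b'}J_{ab}$
must split the cycle that has just been created. The point $a'$ determines
$b'$, and the sum over the blocks cancels the terms with $a'\neq a$. What
remains is $kl(k+l):\!E_{\al'\al}E_{\be'\be}\!:u_i$. On $M$, only the integral
$\ga$ contributes, by (\ref{vanish}). So for almost all integral $\ga$,
\begin{equation}\label{join}
\langle v',K_\ga^{\al'\be'}J^\ga_{\al\be}v\rangle
=kl(k+l)\,\langle v',:\!E_{\al'\al}E_{\be'\be}\!:v\rangle .
\end{equation}
With $\al'=\al$ and $\be'=\be$ this gives (2). If $k=l$, take $\al'=\be$ and
$\be'=\al$, and use $J^\ga_{\al\be}=J^\ga_{\be\al}$. We obtain
$$E_{\be\al}E_{\al\be}=N_\be(N_\al+1)\quad\mbox{on }M,$$
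which gives (1).
\prend

We can now prove the theorem stated in the introduction.

\vspace{3mm}
\noindent{\bf Main Theorem}\quad{\it
For $t\in\C\setminus\N$, the VOA $V^{(t)}$ is simple and has properties
{\rm (1), (2), (3)}.}

\pr
Property (1) was proved in Section 3. For (2), let $M$ be as in (A1). We begin
with an observation.
\begin{quote}
$(*)$\ \ Suppose that the support of $m\in\CM$ contains distinct vectors
$\al,\be\neq o$, and that $|\al|$ is the greatest length in the support. Then
$\CM$ contains an element of weight $\wt(m)-\en_\al-\en_\be+1<\wt(m)$.
\end{quote}
Indeed, join $\al$ and $\be$. No other vector of length $|\al|+|\be|$ is in the
support, so the resulting cycle can be moved to a vector of energy $1$. The
inequality follows from (\ref{gap}).

Let $m\in\CM$ have the lowest weight $r$. By $(*)$, its support contains at most
one vector other than $o$. Suppose it contains such a vector $\ga$, of length
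$k$. By (\ref{gap}) there is another vector $\ga'$ with the same length and
energy. Then $m-\de_\ga+\de_{\ga'}$ lies in $\CM$ and also has weight $r$. So
$(*)$ forces $m_\ga=1$, and (\ref{weight}) gives
$$m=\de_\ga+(t-k)\de_o .$$
Since $t\notin\N$, we have $m_o\neq-1$. If $k=1$, we move $\ga$ to $o$, which
lowers the weight. If $k\geq2$, we split $\ga$ into vectors $\al,\be\neq o$ of
lengths $k-1$ and $1$. We then move $\be$ to $o$, and $\al$ to a vector of energy
$1$. This lowers the weight by $\en_\ga\geq1$. Both cases contradict the choice
of $m$. Hence $m=t\de_o$ and $r=0$.

On $M_0$, the operator $L(-1)=\omega[1]$ is a finite linear combination of
$E_{\al\be}$ with $\al,\be$ integral and $\en_\al=\en_\be+1$. By (\ref{gap}),
$\al,\be\neq o$ and $\en_\al+\en_\be\geq3$. If $E_{\al\be}M_0\neq0$, then
$t\de_o+\de_\al-\de_\be\in\CM$ has weight $1$, and $(*)$ produces a negative
weight. So $L(-1)M_0=0$.

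Every module is a direct sum of modules of the form (A1). We have thus shown
that every nonzero $V^{(t)}$-module $M$ has weights in $\N$, that $M_0\neq0$, and
that $L(-1)M_0=0$. By \cite{L1}, a vector killed by $L(-1)$ is the image of $\1$
under a module homomorphism from the VOA. So there is a homomorphism
$V^{(t)}\otimes M_0\to M$ that is bijective in weight zero. Its kernel and
cokernel are modules with no vectors of weight zero, so they vanish. This proves
(2). A nonzero ideal of $V^{(t)}$ meets $V^{(t)}_0=\C\1$, so $V^{(t)}$ is simple.

For (3), put $V=V^{(t)}\otimes V^{(1-t)}$. Clearly (b) and (c) hold. Let $M$ be a
$V$-module. The generalized eigenspaces in $M$ of the operator $L(0)$ of either
factor are modules for the other factor. So $M$ is a direct sum of copies of each
factor. A vector whose weight is lowest in its coset of $\Z$ therefore has weight
zero for both factors, and it is killed by $L(-1)$. As above, $V$ is simple and
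$M$ is a direct sum of copies of $V$.

Finally, $V^{(t)}_2=U_2$ with its product $a_{(1)}b$, which is the Griess
algebra. So $V_2$ is the direct sum of two Griess algebras, and
$V\not\cong V^\natural$. The Griess algebra is indecomposable. Indeed, the
identity elements of its indecomposable ideals span an associative subalgebra
stable under the Monster, and this must be $\C\omega$ because $U_2/\C\omega$ is
irreducible and $U_2$ is not associative. Hence $V$ determines the conformal
vectors of its two factors, and with them the central charges $24t$ and
$24(1-t)$.
\prend

\noindent{\bf Example}\quad
Let $t=n\in\N$. The map $[\ ]_n$ induces a homomorphism from $V^{(n)}$ onto the
symmetric orbifold $\CA_n^{\Sigma_n}$. Its kernel contains the integral
vectors $\al\neq o$ of length $n+1$, and it is a nonzero module of positive
lowest weight. So the hypothesis $t\notin\N$ is sharp. This is the case
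$m_o=-1$ in the proof above.

The same module shows that $\omega$ is nonzero in Zhu's algebra
$A(V^{(n)})=V^{(n)}/O(V^{(n)})$. Consider the condition that $\omega$ is a linear
combination of the standard generators $a\circ b$ of $O(V^{(t)})$ with
$\wt\,a,\wt\,b\leq D$. It asks for a solution of a finite linear system depending
polynomially on $t$, so it holds on a finite or a cofinite subset of $\C$. Since
it fails on $\N$, this subset is finite. Hence $\omega\neq0$ in $A(V^{(t)})$ for
all but countably many $t$. For these $t$ there are $\N$-graded weak modules that
are not sums of copies of $V^{(t)}$. This is why the Main Theorem leaves Zhu's
conjecture open.

\end{document}
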